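\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FFF}{\mathcal F}
\newcommand{\GGG}{\mathcal G}
\newcommand{\HHH}{\mathcal H}
\newcommand{\MMM}{\mathcal M}
\newcommand{\NNN}{\mathcal N}
\newcommand{\OOO}{\mathcal O}
\newcommand{\WWW}{\mathcal W}
\newcommand{\bN}{\mathbf N}
\newcommand{\dbar}{\overline\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Vol}{\operatorname{Vol}}

\title{Hamiltonian Gromov--Witten pseudo-cycles for arbitrary actions}
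\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we construct Hamiltonian Gromov--Witten invariants, by means of pseudo-cycles of smooth solutions, for every Hamiltonian action of a compact connected Lie group on a compact symplectic manifold. To do so we couple the vortex equations to an auxiliary holomorphic section. The invariants are rational, and they are integers if stabilisers are trivial and no holomorphic sphere has negative Chern number. We also prove that some change in the equations is necessary. For a semi-free circle action on a toric Fano fivefold, and an open set of invariant complex structures and perturbations, the original moduli space has a boundary of codimension one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hamiltonian Gromov--Witten invariants count solutions of the vortex equations with values in a symplectic manifold which carries a Hamiltonian action. They were introduced by Mundet i Riera \cite{Mu} and, independently, by Cieliebak, Gaio and Salamon \cite{CGS}. The main theorem of \cite{Mu} says that, for a generic invariant (almost) complex structure and a generic perturbation, the evaluation map is a pseudo-cycle whose bordism class does not depend on these choices. It concerns actions of $S^1$ on a compact manifold $F$ such that
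\begin{enumerate}
\item[(H1)] the action is semi-free;
\item[(H2)] $F$ is monotone;
\item[(H3)] every fixed component $F_k$ is monotone, and $c_1(TF_k)\leq c_1(TF)$ on the holomorphic spheres contained in $F_k$;
\item[(H4)] every fixed component has real codimension at most $6$.
\end{enumerate}
(We quote (H3) in the form in which the proof uses it.)

One would like to know how much of this theorem survives without the hypotheses. We give two answers. If a holomorphic section of an auxiliary bundle is added to the unknowns, then all four hypotheses can be dropped, at the price of a denominator, and $S^1$ can be replaced by any compact connected group (Theorem \ref{A}). If the equations are left as they are, then the theorem becomes false as soon as the inequality in (H3) is dropped (Theorem \ref{B}).

Invariants for nonabelian groups were defined by Cieliebak, Gaio, Mundet i Riera and Salamon \cite{CGMS} when $F$ is symplectically aspherical. The closest result to Theorem \ref{A} is that of Ott \cite{Ot1}, who treats monotone manifolds using a non-local version of the equations. For projective targets there is an algebraic theory, due to Gonz\'alez and Woodward (see \cite{GW,Wo}). Compactness theorems can be found in \cite{Mu,MT,Ot2}. Our construction needs no positivity, and it uses neither gluing nor virtual cycles.

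The paper is organised as follows. The remainder of this section sets up the equations and states the results. In Section \ref{s:comp} we introduce the auxiliary sections and prove compactness. Section \ref{s:smooth} deals with smoothness of the moduli spaces, and in Section \ref{s:def} we define the invariants and prove Theorem \ref{A}. Section \ref{s:inv}, which is independent of Sections \ref{s:comp}--\ref{s:def}, contains the proof of Theorem \ref{B}.

\subsection{The equations}
Let $G$ be a compact connected Lie group. Fix a faithful unitary representation $V$ of $G$ which has a trivial summand, and identify $\mathfrak g$ with its dual by means of $\la\xi,\eta\ra=-\operatorname{Tr}_V\xi\eta$. Let $(F^{2n},\omega)$ be a compact symplectic manifold with a Hamiltonian action of $G$, moment map $\mu$, and invariant compatible complex structure $I$. We write $F_G$ for the Borel construction. Let $\Sigma$ be a compact connected Riemann surface of genus $g$ with an area form, and let $\Lambda$ be the contraction with this form. A class $\beta\in H_2^G(F;\ZZ)$ determines a principal $G$-bundle $E\to\Sigma$, and we put $\FFF=E\times_GF$.

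Fix $x_0\in\Sigma$, a frame of $E$ at $x_0$, and a maximal torus $T\subset G$. Let $H$ be either $G$ or $T$, and let $\GGG$ be the group of gauge transformations whose value at $x_0$ lies in $H$. Take $c$ in the centre of $\mathfrak h$, and write $c=c'+c''$ with $c'$ central in $\mathfrak g$ and $c''$ orthogonal to the centre. For a connection $A$ put
$$c_A=c'+\chi\operatorname{par}_A(c'').$$
Here $\chi$ is a function of mean value one supported in a disk centred at $x_0$, and $\operatorname{par}_A$ is parallel transport along the radii. The equations on a connection $A$ and a section $\phi$ of $\FFF$ are
\begin{equation}\label{equs}
\dbar_A\phi=\rho_1,\qquad \Lambda F_A+\mu(\phi)=c_A+\rho_2.
\end{equation}
The term $\rho_1$ is a $G$-invariant antilinear map $T\Sigma\to TF$ over $\Sigma\times F$, and $\rho_2$ is a function on $\Sigma$ with values in the centre of $\mathfrak g$. When $H=G$ we have $c_A=c$, and for $G=S^1$ we obtain the perturbed equations of \cite{Mu}.

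A solution is called a \emph{twisted holomorphic curve} (THC). We write $\MMM$ for the set of THCs of class $\beta$ modulo $\GGG$. Its virtual dimension is
$$d=d(\beta)=2\la c_1^G(TF),\beta\ra+2(n-\dim G)(1-g)+\dim G/H.$$
We refer to $\omega,\mu,I,c,\chi,\rho$, together with the conformal structure and area form of $\Sigma$, as \emph{the data}.

\begin{definition}
A \emph{configuration} $(C,A,\phi)$ consists of a nodal curve $C$ obtained by attaching trees of spheres to $\Sigma$, a connection $A$ on $E$, and a map $\phi:C\to\FFF$ covering the contraction $C\to\Sigma$. Spheres on which $\phi$ is constant must contain at least three nodes. The configuration is a \emph{cusp THC} if its \emph{principal part} $(A,\phi|_\Sigma)$ satisfies (\ref{equs}) and $\phi$ is holomorphic on the spheres (there may be no spheres). The data are \emph{off the walls} if the principal part of every cusp THC of class $\beta$ has finite stabiliser in $\GGG$.
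\end{definition}

\subsection{The choice of $c$}

\begin{lemma}
There is a locally finite union $\mathcal C\subset\mathfrak t$ of affine hyperplanes such that the data are off the walls whenever $c+\overline{\rho_2}\notin\mathcal C$, where $\overline{\rho_2}$ is the mean value of $\rho_2$.
\end{lemma}
\begin{proof}
Suppose that a THC has infinite stabiliser. We regard the stabiliser as a subgroup of $H$ by evaluating at $x_0$. After a gauge transformation its intersection $S$ with $T$ is infinite. The group $S$ consists of the elements of $T$ which commute with all holonomies and fix all parallel transports to $x_0$ of values of $\phi$. So $S$ is an intersection of isotropy groups of the action of $T$ on the compact manifold $G\sqcup F$, and there are finitely many such subgroups. In the Lie algebra of each infinite one choose $\xi\neq0$ with $\exp(2\pi\xi)=1$.

The element $\xi$ chosen for $S$ extends to a parallel section of the adjoint bundle. The function $\la\xi,\mu(\phi)\ra$ takes values in the finite set of critical values of $\la\xi,\mu\ra$, so it is a constant $\kappa$. Chern--Weil theory for the eigenbundles of $\xi$ in $E\times_GV$ gives $\int\la\xi,F_A\ra\in2\pi\ZZ$. Pairing the second equation with $\xi$ and integrating, we get $\la\xi,c+\overline{\rho_2}\ra\in\kappa+2\pi\ZZ/\Vol(\Sigma)$.
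\end{proof}

For $G=S^1$ the integer in this formula is fixed by $E$, and we recover the finite set excluded in \cite{Mu}. For nonabelian $G$ the whole centre may lie in $\mathcal C$. This is the reason for allowing $H=T$: with that choice, \emph{every} action admits data off the walls.

\subsection{The invariants}
Recall that a subset of a manifold has \emph{dimension at most $k$} if it is covered by countably many smooth images of manifolds of dimension at most $k$. The \emph{limit set} of a map consists of the limits of the images of sequences with no convergent subsequence. A \emph{pseudo-cycle} is a smooth map from an oriented $k$-manifold to a closed manifold whose limit set has dimension at most $k-2$. It can be paired with cohomology classes by intersecting it with dual cycles \cite[\S6.5]{MS}.

\begin{main}\label{A}
Let $F$ be any compact Hamiltonian $G$-manifold, and suppose that the data are off the walls. One can couple {\rm(\ref{equs})} to a holomorphic section of an auxiliary bundle, subject to finitely many scalar constraints (see {\rm(\ref{equs2})} and {\rm(\ref{side})}), so that the following holds for an integer $N>0$ determined by the coupling.

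{\rm(i)} For a dense set of small perturbations, the moduli space $\NNN$ of solutions with domain $\Sigma$ is an oriented manifold of dimension $d$, and for every $p\geq0$ the evaluation map
$$\ev:\NNN\times\Sigma^p\to Y_0\times Y^p$$
is a pseudo-cycle. Here $Y_0$ and $Y$ are closed oriented manifolds with maps to $F_H$ and $\Sigma\times F_G$ respectively.

{\rm(ii)} For $\alpha_0\in H^*_H(F;\QQ)$ and $\alpha_1,\dots,\alpha_p\in H^*_G(\Sigma\times F;\QQ)$, the number
$$\Psi_{\Sigma,\beta,c}(\alpha_0;\alpha_1,\dots,\alpha_p)=\frac1N\la\alpha_0\times\dots\times\alpha_p,[\ev]\ra$$
depends neither on the coupling nor on the perturbation. It is constant along any path of data off the walls.

{\rm(iii)} Suppose that $c_1(TF)\geq0$ on every $I$-holomorphic sphere. If the orders of the stabilisers of the principal parts all divide $m$, then $N$ can be taken to be a power of $m$. In particular, if these stabilisers are trivial then $\Psi$ is an integer on integral classes.

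{\rm(iv)} Suppose that $H=G$ and that condition {\rm(R)} below holds. Then $\Psi$ is the invariant defined, as in \cite{Mu}, by the pseudo-cycle $\MMM\times\Sigma^p$ itself.
\end{main}

The condition in (iv) is the one which \cite[\S5.3]{Mu} deduces, for generic data, from (H1)--(H4):
\begin{enumerate}
\item[(R)] The THCs of class $\beta$ are regular and have trivial stabiliser. There are countably many smooth families of cusp THCs, each of dimension at most $d-2$, such that every cusp THC of class $\beta$ containing a sphere has, up to gauge, the same principal part and image as a member of one of them.
\end{enumerate}
The classes on the Jacobian used in \cite{Mu} are products of slant products of the universal Chern class with elements of $H_1(\Sigma)$, so they are among our insertions.

Thus for $G=S^1$ none of (H1)--(H4) is needed for rational invariants, and (H1) and (H2) suffice for integer ones. The next theorem shows that this cannot be achieved with the original equations.

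\begin{main}\label{B}
There is a toric Fano manifold $(F,\omega,I_0)$ of complex dimension five, with $[\omega]=c_1(TF)$, and a semi-free Hamiltonian action of $S^1$ whose fixed components are monotone and of real codimension four, with the following property. For suitable $\beta$, $c$ and $p$, and for $\Sigma$ a round sphere of any sufficiently small area, there is an open set of pairs $(I,\rho)$, off the walls and having $(I_0,0)$ in its closure, for which the limit set of the evaluation map
$$\MMM\times\Sigma^p\to(\Sigma\times F/S^1)^p$$
has Hausdorff dimension at least $d+2p-1$.
\end{main}

The target used in \cite{Mu} is a closed manifold with a Lipschitz map to $(\Sigma\times F/S^1)^p$. Hence for these pairs the evaluation map of \cite{Mu} is not a pseudo-cycle.

\medskip
\noindent{\bf Remarks.}

\noindent{\bf 1.} Denominators do occur. If $S^1$ acts on $S^2$ by rotations with kernel $\ZZ/m\ZZ$, $\Sigma=\CP^1$, $\beta=0$ and $c$ is an interior value of $\mu$, there is one THC. It is regular, its stabiliser has order $m$, and the construction gives $\Psi=\pm1/m$. We make no claim of integrality in the presence of spheres of negative Chern number.

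\noindent{\bf 2.} The manifold in Theorem \ref{B} satisfies every hypothesis of \cite{Mu} except the inequality in (H3). We do not decide whether each of the other hypotheses is also necessary for the original equations.

\noindent{\bf 3.} Several ideas come from elsewhere. Siebert \cite{Si} and Abouzaid, McLean and Smith \cite{AMS} rigidify a curve using holomorphic sections of the pullback of a positive line bundle. Cieliebak and Mohnke \cite{CM} represent ordinary genus zero invariants by pseudo-cycles divided by an integer, using Donaldson hypersurfaces. Subsection \ref{ss:constraints} adapts the method by which Kresch and Vistoli \cite{KV} cover a stack by a scheme. The term $c_A$ imitates the parabolic weights of Mehta and Seshadri \cite{MeS}. The rescaling of normal directions in Section \ref{s:inv} is in the spirit of Ionel and Parker \cite{IP}.

\section{Auxiliary sections and compactness}\label{s:comp}

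Transversality fails because of symmetries: a sphere may be multiply covered, or preserved by an element of $G$. We will add to each solution enough holomorphic sections to destroy these symmetries. Throughout, $K$ denotes a constant which may change from line to line.

\subsection{A bundle with many sections}
Let $L\to F$ be an equivariant Hermitian line bundle with an invariant unitary connection. We call $L$ \emph{positive} if its curvature form tames $I$. Such bundles exist. Indeed, a small equivariant deformation of $(\omega,\mu)$ has rational class, a multiple of this class is $c_1^G(L)$ for some $L$ \cite{Mu2}, and we can average a connection with the required curvature. We take $L$ positive, except that under the hypothesis of Theorem \ref{A}(iii) we also allow $L$ to be trivial.

Take $\epsilon_0>0$ so small that $\omega$, and the curvature of $L$ if it is positive, uniformly tame all structures within $\epsilon_0$ of $I$. Call a configuration of class $\beta$ \emph{admissible} if it satisfies the equations of a cusp THC with $I$ and $\rho$ replaced by quantities which depend on the point of $C$ and differ from them by at most $\epsilon_0$. Admissible configurations satisfy
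\begin{equation}\label{bounds}
\sup|F_A|\leq K,\qquad\int_C|d_A\phi|^2\leq K.
\end{equation}
The first bound comes from the second equation. The second follows by taming, since $\int_C\omega(d_A\phi,d_A\phi)$ differs from a topological number by $\pm\int\la\mu(\phi),F_A\ra$.

Let $\Theta\to\Sigma$ be a Hermitian line bundle with a unitary connection, and put $W=\Theta\boxtimes(L\otimes V)\to\Sigma\times F$. It induces a bundle $\WWW\to\FFF$, on which $A$ determines a connection. So $\phi^*\WWW\to C$ is a holomorphic bundle, and we set
$$\HHH=H^0(C,\phi^*\WWW).$$
Let $\lambda$ be the area measure of $\Sigma$, to which we add the energy measure $|d_A\phi|^2$ of $C$ if $L$ is positive. We write $\|\cdot\|$ for the norm of $L^2(\lambda)$.

\begin{lemma}\label{ample}
If $\deg\Theta$ is large, then the following holds for every admissible configuration.

{\rm(a)} $H^1(C,\phi^*\WWW)=0$, the space $\HHH$ generates every fibre, and $\|\cdot\|$ is a norm on $\HHH$. The number $h=\dim\HHH$ depends only on $\beta$.

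{\rm(b)} Suppose that $L$ is positive. If $x$ is a smooth point of $C$ on a nonconstant sphere and $x'\neq x$, then some element of $\HHH$ vanishes at $x'$ and not at $x$.
\end{lemma}
\begin{proof}
On $\Sigma$ the bundle is the product of $E\times_GV$, whose curvature is bounded, and a line bundle of degree at least $\deg\Theta-K$, by (\ref{bounds}). Give the line bundle a metric of constant curvature. If $\deg\Theta$ is large, the Bochner formula gives $H^1(\Sigma,\phi^*\WWW(-x))=0$ for all $x$.

On a sphere the bundle is $\OOO(k)\otimes V$ with $k\geq0$, and $k>0$ exactly when $L$ is positive and the sphere is nonconstant. Adding one sphere at a time, we see that on every connected subcurve the bundle has no $H^1$ and is generated by its sections. Sections are constant on spheres with $k=0$, and all other components lie in the support of $\lambda$. Together with Riemann--Roch, this proves (a).

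For (b), let $B$ be the sphere containing $x$. Let $x''\in B$ be $x'$ if $x'\in B$, and otherwise the node leading to $x'$. Take a section on $B$ which vanishes at $x''$ and not at $x$. Extend it by zero beyond $x''$, and in any way beyond the other nodes.
\end{proof}

\subsection{The enlarged equations}
Let $M\geq0$ be an integer, and let $X$ be the total space of $\Hom(\CC^M,W)\to\Sigma\times F$. The group $G\times S^1$ acts on $X$, the circle by scalars. Because $V$ is faithful and has a trivial summand, the action is free on the open set $X^*$ of surjective maps. We write $\mathcal X^*\subset\mathcal X\to\FFF$ for the spaces obtained by twisting with $E$.

A \emph{perturbation} $\nu=(\nu_0,\nu_1,\nu_2)$ is a smooth $(G\times S^1)$-invariant section over $X$ of the pullback of
$$\operatorname{End}(TF)\oplus\Hom_{\mathbb R}(T\Sigma,TF)\oplus\mathfrak g.$$
Put $I_\nu=e^{\nu_0}Ie^{-\nu_0}$. Our unknowns are a configuration and a section $s=(s_1,\dots,s_M)$ of $(\phi^*\WWW)^M$. They define a map $u=(\phi,s):C\to\mathcal X$. The equations are
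\begin{equation}\label{equs2}
\left\{\begin{array}{ll}
(d_A\phi-\rho_1-\nu_1(u))^{0,1}=0&\text{on $C$, with respect to $I_\nu(u)$},\\
\Lambda F_A+\mu(\phi)=c_A+\rho_2+\nu_2(u)&\text{on $\Sigma$},\\
\dbar s=0&\text{on $C$}.
\end{array}\right.
\end{equation}
The forms $\rho_1$ and $\nu_1$ are pulled back from $\Sigma$, so they vanish on the spheres. The equations are invariant under $\GGG\times S^1$. We only consider solutions with $|s|\leq r$, for a constant $r$ fixed below, and perturbations so small on this region that solutions are admissible.

\subsection{Compactness}
We use the theorem of Ivashkovich and Shevchishin \cite[Theorem 1.1]{IS}. It says that if continuous complex structures $J_k$ converge uniformly to $J$, then stable $J_k$-holomorphic curves of fixed genus and bounded area in a compact set have a subsequence converging to a stable $J$-holomorphic curve. The convergence is uniform, for suitable parametrisations, and it holds in $L^4_1$ away from the nodes of the limit.

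\begin{prop}\label{compact}
Let $(C_k,A_k,u_k)$ be solutions of {\rm(\ref{equs2})} of class $\beta$, with $|s_k|\leq r$, for data and perturbations which converge in $C^\infty$. Let $e_k$ be an orthonormal basis of $\HHH_k$. After passing to a subsequence and applying gauge transformations trivial at $x_0$, the $A_k$ converge in $C^0$ and $(u_k,e_k)$ converges in the above sense. The limit is a solution of class $\beta$ with an orthonormal basis $e$, and the images of $\lambda_k$ under $(u_k,e_k)$ converge weakly to the image of $\lambda$.
\end{prop}
\begin{proof}
By (\ref{bounds}) and Uhlenbeck's theorem \cite{Uh} we may assume that $A_k\to A$ weakly in $L^4_1$, hence in $C^0$. Since $G$ is compact and connected, the gauge transformations can be taken trivial at $x_0$.

Put $\hat e_k=e_k/\max(1,\sup|e_k|)$. The first and third equations say that $(u_k,\hat e_k)$ is a holomorphic curve in the total space of $\WWW^{M+h}$, for a complex structure which depends continuously on $A_k\in C^0$. The curvature of $\phi_k^*\WWW$ is bounded in $L^1$ by (\ref{bounds}). So the Weitzenb\"ock formula gives $\int|\nabla\sigma|^2\leq K\sup|\sigma|^2$ for holomorphic sections $\sigma$, and the curves have bounded area. We can therefore apply \cite{IS}.

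The limit has genus $g$ and degree one over $\Sigma$, so it consists of $\Sigma$ and trees of spheres. Where $\phi$ is constant so are the sections, and hence stability holds for $\phi$ itself. The second equation passes to the limit. In Coulomb gauge one then bootstraps in H\"older spaces to see that the limit is smooth; note that $c_A$ is as regular as $A$.

No energy is lost in the necks. Indeed, a neck is mapped to a small ball where an exact form tames all the structures, so Stokes' theorem bounds its area by the squares of the lengths of its boundary loops. Thus the measures converge. If $\sup|e_k|$ were unbounded, then $\hat e_k$ would subconverge to a nonzero tuple of holomorphic sections of norm zero, contradicting Lemma \ref{ample}(a). So $e_k$ converges too, and its limit is orthonormal.
\end{proof}

The proposition allows $M=0$. The bases may also be taken for any other bundle as in Lemma \ref{ample}, with the same proof. In particular we can fix $r$ so that $\sup|e|\leq r/2$ for all orthonormal bases over all cusp THCs of class $\beta$. We use Hilbert--Schmidt norms for tuples.

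\subsection{The constraints}\label{ss:constraints}
A \emph{framed} configuration is a configuration with an orthonormal basis $e$ of $\HHH$, taken up to isomorphisms of $C$ and gauge transformations trivial at $x_0$. The group $\Gamma=H\times U(h)$ acts on framed configurations. We consider two kinds of \emph{test functions} on them.
\begin{enumerate}
\item The matrix entries of the holonomy of $A$ along a loop at $x_0$.
\item Cover $\Sigma$ by finitely many disks $D_i$, each with a smooth family of paths from $x_0$ to its points. Parallel transport trivialises $E$ on $D_i$, and turns $(\phi,e)$ into a map $u_i$ from the part of $C$ over $D_i$ to $\Hom(\CC^h,W)|_{D_i}$. We take $\int\psi(u_i)\,d\lambda$, where $\psi$ is smooth and compactly supported and its $\Gamma$-translates span a finite dimensional space.
\end{enumerate}
Test functions are continuous for the convergence of Proposition \ref{compact}, and they are smooth along smooth families of fixed topological type. A finite dimensional invariant space of test functions defines an equivariant map $\Phi$ to a representation $U$ of $\Gamma$.

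\begin{lemma}\label{Phi}
One can choose $\Phi$ and an integer $m\geq1$ so that $\Phi$ sends all framed cusp THCs of class $\beta$ to the open set $U^\circ\subset U$ of points whose stabiliser has order dividing $m$. If $L$ is trivial, $m$ may be any common multiple of the orders of the stabilisers of the principal parts.
\end{lemma}
\begin{proof}
Fix a framed cusp THC $z$, and let $\Gamma_z$ be the group which fixes the values at $z$ of all test functions. Take $(\gamma_1,\gamma_2)\in\Gamma_z$. Then $\gamma_1$ commutes with all holonomies, so it extends to a parallel gauge transformation. By the Peter--Weyl theorem, $(\gamma_1,\gamma_2)$ preserves the image of $\lambda$ under $(\phi,e)$, and hence its support. It also preserves the fibres over $\Sigma$, so it fixes $(\phi,e)|_\Sigma$ pointwise. Thus $\gamma_1$ lies in the finite stabiliser of the principal part.

If $L$ is trivial, sections are determined by their restriction to $\Sigma$, so $\gamma_1$ determines $\gamma_2$. If $L$ is positive, the support is the whole image of $(\phi,e)$, whose fibres over $\FFF$ are finite. The identity component of $\Gamma_z$ has $\gamma_1=1$, so it fixes this image pointwise and is trivial. In both cases $\Gamma_z$ is finite.

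By the descending chain condition for closed subgroups, there is some $\Phi_z$ for which $\Phi_z(z)$ has stabiliser $\Gamma_z$. By the slice theorem, nearby points have stabilisers conjugate to subgroups of $\Gamma_z$. Proposition \ref{compact} with $M=0$ shows that finitely many $\Phi_z$ suffice. We take their direct sum.
\end{proof}

The set $\Phi(\{\text{framed cusp THCs of class }\beta\})$ is compact. Choose invariant open neighbourhoods $U'\Subset U''\Subset U^\circ$ of it. Only now do we fix $M\geq h$, subject to
\begin{equation}\label{M}
2(M-h+1)>\dim U.
\end{equation}
Let $S$ be the unit sphere of $\Hom(\CC^M,\CC^h)$. If $(\gamma,\theta)\in\Gamma\times S^1$ fixes a point of $U^\circ\times S$, then $\gamma^m=1$ and therefore $\theta^m=1$. By averaging bump functions we obtain smooth $\Gamma$-invariant functions $f_1,\dots,f_l:U\times S\to\CC$, of weight $m$ under $S^1$, with no common zero on $\overline{U''}\times S$. For a complex matrix $a$ of size $(Mh-1)\times l$ put
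$$f=a\cdot(f_1,\dots,f_l)^t,\qquad N=m^{Mh-1}.$$
On each copy of $S/S^1=\CP^{Mh-1}$ the map $f$ is a section of $\OOO(m)^{\oplus(Mh-1)}$, a bundle of Euler number $N$.

The non-surjective maps have complex codimension $M-h+1$ in $\CP^{Mh-1}$. By (\ref{M}) and Sard's theorem, for almost all $a$,
\begin{equation}\label{surj}
f(w,\zeta)=0\ \text{ and }\ w\in\overline{U'}\quad\Longrightarrow\quad\zeta\text{ is surjective}.
\end{equation}
This is an open condition on $a$, and we assume it from now on.

Given a solution of (\ref{equs2}) with $\|s\|=1$, choose an orthonormal basis $e$ of $\HHH$ and write $s=e\circ\zeta$ with $\zeta\in S$. The value $f(s):=f(\Phi,\zeta)$ is independent of $e$ and is invariant under $\GGG$. We impose
\begin{equation}\label{side}
\|s\|=1,\qquad f(s)=0,\qquad\sup|s|\leq r.
\end{equation}
We call the choice of $L,\Theta,r,\Phi,m,U',M,f$ a \emph{coupling}.

\begin{lemma}\label{small}
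For all sufficiently small changes of the data, of $a$, and of $\nu=0$, the following holds. Over every solution of {\rm(\ref{equs2})} of class $\beta$ with $|s|\leq r$, every orthonormal basis satisfies $\sup|e|<r$ and $\Phi\in U'$. If {\rm(\ref{side})} holds as well, then $\sup|s|<r$ and $s_1,\dots,s_M$ span $\HHH$.
\end{lemma}
\begin{proof}
A sequence of counterexamples to the first assertion would subconverge, by Proposition \ref{compact}, to a framed cusp THC violating the choice of $r$ or of $U'$. The second assertion follows from $|s|\leq|e|$ and (\ref{surj}).
\end{proof}

From now on ``small'' means small enough for this lemma. Conditions (\ref{side}) pass to the limit in Proposition \ref{compact}.

We will also need several couplings at once. In that case $X$ is the fibre product of their total spaces, there is one circle for each coupling, and $X^*$ is the set where all the maps are surjective. We impose (\ref{side}) for each coupling, and $N$ is the product of the corresponding integers. Everything above and below then holds with the same proofs.

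\section{Smoothness of the moduli space}\label{s:smooth}

A solution with values in $\mathcal X^*$ induces a map $\bar u:C\to X^*/(G\times S^1)$. We call the solution \emph{simple} if every nonconstant sphere contains a dense set of points $x$ at which $\bar u$ is an immersion and $\bar u^{-1}(\bar u(x))=\{x\}$. Simple solutions have no automorphisms.

\begin{lemma}\label{simple}
Let $\nu$ be small. Every solution of {\rm(\ref{equs2})} and {\rm(\ref{side})} of class $\beta$ takes values in $\mathcal X^*$. If $L$ is positive, it is simple. If $L$ is trivial, it has the same principal part and image as a simple solution of a class $\beta'$ with $d(\beta')\leq d$.
\end{lemma}
\begin{proof}
The first assertion follows from Lemmas \ref{ample}(a) and \ref{small}.

Let $L$ be positive. The subspace $\operatorname{Ker}s(x)\subset\CC^M$ depends only on $\bar u(x)$. Since $s$ spans $\HHH$, Lemma \ref{ample}(b) gives $\bar u^{-1}(\bar u(x))=\{x\}$ for every smooth point $x$ on a nonconstant sphere. By the constant rank theorem, an injective smooth map is an immersion on a dense set.

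Let $L$ be trivial. On each tree $s$ is a constant surjection. So $\phi$ is holomorphic there for a fixed structure close to $I$, and $\bar u$ is the composition of $\phi$ with an embedding of $F$. By \cite[Proposition 6.1.2]{MS} we can replace each tree, marked at its root, by a simple stable map with the same image. This lowers the multiplicities of the underlying simple spheres. These spheres have bounded energy, so for small $\nu$ they have $c_1\geq0$, by Gromov compactness and the hypothesis on $I$. Hence $d(\beta')\leq d$. The space $\HHH$ and conditions (\ref{side}) involve only the principal part, and so they are unaffected.
\end{proof}

The \emph{type} of a solution records its dual graph, the homology classes of its components, and which tree, if any, is attached at $x_0$. We only consider the countably many types arising in Lemma \ref{simple}. Let $\NNN_\tau$ be the set of simple solutions of (\ref{equs2}) and (\ref{side}) of type $\tau$, with $\sup|s|<r$ and $\Phi\in U'$, modulo $\GGG\times S^1$ and isomorphisms of $C$. The type of class $\beta$ with no spheres gives the space $\NNN$ of Theorem \ref{A}.

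\begin{prop}\label{regular}
For a dense set of small $(\nu,a)$, which we call \emph{regular}, all the $\NNN_\tau$ are cut out transversely. If $\tau$ has total class $\beta'$ and $k$ spheres, then $\dim\NNN_\tau=d(\beta')-2k$, or two less if a tree is attached at $x_0$. The manifold $\NNN$ is oriented. Any two regular choices, for nearby data, are joined by a path along which the parametrised spaces are cut out transversely.
\end{prop}
\begin{proof}
We first omit the condition $f=0$. Take a simple solution, keep its nodes fixed, and consider continuous maps of class $L^4_1$ on $C$. The linearisation of (\ref{equs2}) and of $\|s\|^2$ with respect to $(A,\phi,s)$ has closed range of finite codimension. Suppose that $(\eta_\phi,\eta_A,\eta_s,\kappa)$, with $\eta$ in $L^{4/3}$ and $\kappa\in\mathbb R$, annihilates this range and all variations of $\nu$. We prove in four steps that it vanishes.

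The group acts freely on $X^*$, so there a perturbation is an arbitrary section of a vector bundle over the quotient. The map $\bar u|_\Sigma$ is an embedding, since it covers the identity of $\Sigma$. Thus variations of $\nu_1$ and $\nu_2$ produce arbitrary smooth terms in the first two equations on $\Sigma$, and nothing elsewhere. Hence $\eta_A=0$ and $\eta_\phi|_\Sigma=0$.

On a nonconstant sphere, $\eta_\phi$ is smooth away from the nodes by elliptic regularity. By unique continuation, $d\phi\neq0$ on a dense open set. Take a point $x$ of this set as in the definition of simple solutions. A variation of $\nu_0$ supported near $\bar u(x)$ contributes $\frac12\dot I\circ d\phi\circ j$, where $\dot I$ is an arbitrary antilinear endomorphism. It affects only a neighbourhood of $x$. So $\eta_\phi(x)=0$, and by density $\eta_\phi$ vanishes on the sphere.

Next we vary $s$ alone. This does not change the first equation on constant spheres. Therefore $(\eta_s,\kappa)$ annihilates the image of $\dot s\mapsto(\dbar\dot s,2\operatorname{Re}\la s,\dot s\ra)$. This map is onto, because $H^1(C,\phi^*\WWW)=0$ and $s\neq0$. So $\eta_s=0$ and $\kappa=0$.

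Finally, on a tree of constant spheres every $(0,1)$-form is $\dbar\dot\phi$ for some continuous $\dot\phi$, which we may extend to $C$ in any way. So $\eta_\phi$ vanishes there too.

The rest is standard \cite[Chapters 3 and 6]{MS}. To let the nodes move one uses maps of higher regularity, for which the evaluation maps are sufficiently differentiable; surjectivity persists by elliptic regularity. One then applies the Sard--Smale theorem to a separable Banach space of smooth perturbations which is dense in $C^\infty$.

The unknowns $\phi$, $A$ and $s$ contribute to the index, respectively,
$$2\la c_1^G(TF),\beta'\ra+2n(1-g),\qquad(2g-2)\dim G+\dim G/H,\qquad 2Mh.$$
Deformations of $C$ minus automorphisms contribute $-2k$. The condition $\|s\|=1$ and the circle action together contribute $-2$, as in the passage from $\CC^{Mh}$ to $\CP^{Mh-1}$. Apart from this pair and from $\mathfrak g/\mathfrak h$, whose orientation we fix, the gauge fixed operator is complex linear up to a compact operator. This gives the orientation.

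On the resulting manifolds the spaces $\HHH$ form a smooth bundle, so the functions $f_j$ are smooth. They have no common zero. By Sard's theorem, for almost all $a$ the equation $f=0$ is transverse on every such manifold, and it lowers the dimension by $2(Mh-1)$. The argument for paths is the same.
\end{proof}

\section{Definition of the invariants}\label{s:def}

\subsection{The evaluation map is a pseudo-cycle}
Let $X^1\subset X^*$ be the set of maps $s$ with $ss^*=1$. It is compact, and $s\mapsto(ss^*)^{-1/2}s$ is an equivariant retraction onto it. We define
$$Y=X^1/(G\times S^1),\qquad Y_0=X^1|_{x_0}/(H\times S^1).$$
These are closed orientable manifolds. The equivariant projection from the free $G$-space $X^1/S^1$ to $\Sigma\times F$ gives a map $Y\to\Sigma\times F_G$, and similarly we get $Y_0\to F_H$. Evaluating $u$ at $x_0,x_1,\dots,x_p$ and retracting defines $\ev:\NNN\times\Sigma^p\to Y_0\times Y^p$.

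\begin{proof}[Proof of Theorem \ref{A}{\rm(i)}]
Take $(\nu,a)$ small and regular. By Proposition \ref{compact}, a sequence in $\NNN$ subconverges to a solution of (\ref{equs2}) and (\ref{side}), which takes values in $\mathcal X^*$. If the limit has no spheres, elliptic estimates give convergence in $\NNN$. Otherwise, by Lemma \ref{simple}, it has the same image as an element of some $\NNN_\tau$ with $k\geq1$ and $d(\beta')\leq d$.

Since the convergence is uniform, the limit of $\ev$ is obtained by evaluating this element at $p$ points of its domain and at one point over $x_0$. The last point is $x_0$ itself unless a tree is attached there. In that case it has two degrees of freedom, but $\dim\NNN_\tau$ is smaller by two. So the limit set has dimension at most $d-2+2p$.
\end{proof}

The same argument along a path as in Proposition \ref{regular} gives a bordism of pseudo-cycles. Hence, for a fixed coupling or list of couplings, $\Psi$ is independent of the small regular pair $(\nu,a)$ and is unchanged by small variations of the data.

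\subsection{Independence of the coupling}

\begin{lemma}\label{compare}
The numbers $\Psi$ do not change if a further coupling, with $L$ positive, is added to a list.
\end{lemma}
\begin{proof}
Denote the objects of the new coupling by primes. Take $(\nu,a)$ regular for the old list and small for both lists. Let $B=Y_0\times Y^p$ be the old target, and let $\alpha$ be a class of degree $d+2p$ on it. By Thom's theorem, a nonzero multiple of the dual of $\alpha$ is represented by a map $Z\to B$ from a closed oriented manifold. We make it transverse to $\ev$ and disjoint from the images of the types with spheres, which have dimension at most $d+2p-2$. Then finitely many points of $\NNN\times\Sigma^p$ meet $Z$.

Regard $\nu$ as a perturbation for the longer list which does not depend on $s'$. Forgetting $s'$ sends new solutions to old ones, so no new solution with spheres meets $Z$. By Lemma \ref{small}, the new solutions over a point of $\NNN$ are exactly the zeros of $f'$ on $\mathbb P((\HHH')^{M'})$. For generic $a'$ these zeros are transverse over each of our finitely many points, and their signed number is $N'$. They are nondegenerate solutions of the whole system, because its linearisation is triangular and $H^1(\Sigma,\phi^*\WWW')=0$.

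By Proposition \ref{compact} and the implicit function theorem, the signed number of solutions meeting $Z$ is unchanged when we pass to a nearby regular choice for the longer list. The new target fibres over $B$, compatibly with the maps to the Borel constructions. So the pairing with $\alpha$ is multiplied by $N'$, and so is $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}{\rm(ii)} and {\rm(iii)}]
Two couplings with positive $L$ give the same numbers, since by Lemma \ref{compare} each agrees with the list formed by both. In the same way a coupling with trivial $L$ agrees with a positive one. Along a path of data off the walls, $\Psi$ is therefore well defined and locally constant. This proves (ii).

For (iii) take $L$ trivial. Lemma \ref{Phi} allows the given $m$, and $N=m^{Mh-1}$. The pairing of a pseudo-cycle with an integral class is an integer.
\end{proof}

\subsection{Comparison with the original invariants}
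Let $H=G$ and $\alpha_0=1$, and assume (R). The definition in \cite[\S5.2]{Mu} uses a finite dimensional model of the following kind. One has a closed oriented manifold $B$, a principal $G^p$-bundle $\widetilde B\to B$, and an equivariant map $\widetilde B\to(\Sigma\times F)^p$. One also has a gauge invariant map $\ev_B$ to $B$, with an identification of the corresponding fibre of $\widetilde B$ with $\prod E_{x_i}$, under which the equivariant map becomes $(x_i,\phi(x_i))_i$. These last two are smooth functions of $A\in C^0$, of the $x_i$, and of the values of $\phi$ at the $x_i$ and at the points of a finite set $P\subset\Sigma$. The set $P$ is taken dense enough for them to be defined near all the values attained by cusp THCs of class $\beta$. In particular $\ev_B$ is also defined on $\NNN\times\Sigma^p$ when $\nu$ is small. We take $P$ in general position.

\begin{proof}[Proof of Theorem \ref{A}{\rm(iv)}]
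By Sard's theorem, in each family in (R) and in each $\NNN_\tau$ the members with trees over $j$ points of $P$ have codimension $2j$. This compensates for the freedom in the limiting values of $\phi$ at those points. Hence $\ev_B$ is a pseudo-cycle both on $\MMM\times\Sigma^p$ and on $\NNN\times\Sigma^p$. On the latter, $\ev_B$ and $\ev$ together define a pseudo-cycle in the closed manifold
$$\bigl(\widetilde B\times_{(\Sigma\times F)^p}(X^1/S^1)^p\bigr)/G^p,$$
where the two pullbacks of $\alpha_1\times\dots\times\alpha_p$ coincide. So $\Psi$ can be computed using $\ev_B$.

Now repeat the proof of Lemma \ref{compare} with the empty list, $\nu=0$, and $Z\to B$. By (R), we can make $Z$ miss all cusp THCs with spheres. We find that the intersection number of $Z$ with $\NNN\times\Sigma^p$ is $N$ times its intersection number with $\MMM\times\Sigma^p$.
\end{proof}

\section{Invariant complex structures and rational curves in the fixed point set}\label{s:inv}

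In this section we prove Theorem \ref{B}. We will find a family of cusp THCs of the same dimension as $\MMM$. Such a curve can be smoothed only if a certain vector, multiplied by the phase of the smoothing parameter, lies in a real $2$-plane $\Pi\subset\CC^2$. If $\Pi$ is a complex line this imposes two real conditions. For suitable invariant structures $\Pi$ is totally real, and it imposes only one.

\subsection{The manifold}
Let
$$F=\mathbb P(\OOO\oplus\OOO(-2))\times_{\CP^3}\mathbb P(\OOO\oplus\OOO(-1)).$$
Its points are triples $(v,n^+,n^-)$ with $v\in\CP^3$, $n^+\in\OOO(-2)_v\cup\{\infty\}$ and $n^-\in\OOO(-1)_v\cup\{\infty\}$. Let $\theta\in\CC^*$ act by $(v,\theta n^+,\theta^{-1}n^-)$. The action of $S^1$ is semi-free, and it fixes four copies of $\CP^3$. The toric curves are lines in these copies, with $c_1=4\pm2\pm1$, and lines in the fibres, with $c_1=2$. So $F$ is Fano, and we take an invariant K\"ahler form in the class $c_1(TF)$.

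Let $F_0=\{n^+=n^-=0\}$. Its normal bundle is $\bN=\OOO(-2)\oplus\OOO(-1)$. Over $\{v_0\neq0\}$ we trivialise $\OOO(-1)$ by the vector with first coordinate $1$. For small $z_0$ and small $t\neq0$ consider the holomorphic maps $\CP^1\to F$ given by
$$u_{z_0,t}(z)=\bigl([z-z_0:t:0:0],\ \kappa(z-z_0)^2,\ \kappa^{-1}(z-z_0)\bigr),$$
where $\kappa>0$. As $(z_0,t)\to0$ they converge to the cusp curve formed by
$$\phi_*(z)=([1:0:0:0],\kappa z^2,\kappa^{-1}z),\qquad b_*(w)=([w:1:0:0],0,0).$$
Let $E$ be trivial and let $\beta$ be the class of $u_{z_0,t}$. Then $\la c_1,\beta\ra=7$ and $d=22$. Let $\sigma$ be the round area form of total area one, and put $c=\int\mu(\phi_*)\sigma$. This integral is strictly monotone in $\kappa$, so we may assume that $c$ is a regular value of $\mu$. Then the data are off the walls for small $\rho$.

Give $\Sigma=\CP^1$ the area form $\delta\sigma$. In Coulomb gauge, (\ref{equs}) becomes
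\begin{equation}\label{reduced}
\dbar_{A_\phi}\phi=\rho_1,\qquad\int(\mu(\phi)-\rho_2)\sigma=c.
\end{equation}
Here $A_\phi$ is the coclosed form such that $dA_\phi$ is the mean zero part of $\delta(\rho_2-\mu(\phi))\sigma$. The remaining gauge group is $S^1$. The form $A_\phi$ is $O(\delta)$ in $L^4_1$, uniformly in $\phi$, and (\ref{reduced}) makes sense for $\delta=0$. We write $q=(I,\rho,\delta)$, and we always assume that $q$ is close to $q_0=(I_0,0,0)$.

\subsection{The normal operator}
Near $F_0$ write a map as $\phi=(v,\xi)$, with $\xi$ a section of $v^*\bN$. If $\phi$ solves an $S^1$-invariant Cauchy--Riemann equation, then so does its translate $(v,-\xi)$ by $-1\in S^1$. Subtracting the two equations in local coordinates, we get a linear equation for $\Delta=(0,\xi)$:
\begin{equation}\label{linear}
\partial_x\Delta+I(\phi)\partial_y\Delta=\mathsf C\Delta,\qquad|\mathsf C|\leq K(1+|d\phi|).
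\end{equation}
Suppose that a sequence of maps converges locally in $L^4_1$ to a holomorphic curve $b$ in $F_0$, while the inhomogeneous terms tend to zero. Then the equations (\ref{linear}) converge to $D_b\xi=0$, where $D_b$ is the normal part of the linearised Cauchy--Riemann operator. By elliptic estimates, locally bounded real multiples of the $\xi$'s subconverge locally uniformly to a solution.

For $I_0$ the operator $D_{b_*}$ is the Dolbeault operator of $\OOO(-2)\oplus\OOO(-1)$, which is injective. The previous remark, applied to $\xi/\sup|\xi|$, shows that there is $\varepsilon>0$ with the following property: for $I$ near $I_0$, every $I$-holomorphic sphere $b$ within $C^0$ distance $\varepsilon$ of $b_*$ lies in $F_0$ and has $\operatorname{Ker}D_b=0$. We will decrease $\varepsilon$ when needed.

Consider the solutions of $D_b\xi=0$ on $\CC$ with $\xi=O(|w|)$. Near infinity $\xi/w$ satisfies a Cauchy--Riemann equation with bounded coefficients, so it has a limit. The limits form a real subspace
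$$\Pi(I,b)\subset\bN_{b(\infty)}=\bN^+\oplus\bN^-,$$
where $\bN^\pm$ are the weight spaces of $S^1$ with respect to $I$. The solutions are the kernel of an operator on $b^*\bN(\infty)$. For $I_0$ this is the Dolbeault operator of $\OOO(-1)\oplus\OOO$, which is surjective, and $\Pi=\bN^-$. Hence for $I$ near $I_0$ the space $\Pi$ is the graph of a real linear map
$$\ell_{I,b}:\bN^-\to\bN^+$$
depending smoothly on $(I,b)$. This map is $S^1$-equivariant, and therefore \emph{antilinear}.

\begin{lemma}\label{totreal}
If $\varepsilon$ is small, there is an open set of invariant compatible structures $I$, with $I_0$ in its closure, such that $\ell_{I,b}\neq0$ for all $I$-holomorphic $b$ within $\varepsilon$ of $b_*$.
\end{lemma}
\begin{proof}
Let $\mathsf B$ be a tensor on $F_0$ assigning to $\xi\in\bN^-$, antilinearly, an antilinear map $\mathsf B(\xi):TF_0\to\bN^+$. It is $S^1$-equivariant. Choose an invariant field $\mathsf Y$ of symmetric antilinear endomorphisms of $TF$ which vanishes on $F_0$ and whose normal derivative is $\nabla_\xi\mathsf Y=\mathsf B(\xi^-)+\mathsf B(\xi^-)^t$. The structures $I_s=I_0\exp(-sI_0\mathsf Y)$ are invariant and compatible, and they agree with $I_0$ along $F_0$. For a line $b\subset F_0$ their normal operator is
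$$D_b\xi=\dbar\xi+\tfrac s2\mathsf B(\xi^-)\circ db\circ j.$$
This is triangular, so $\ell_{I_s,b}=s\ell_b$ with $\ell_b$ continuous in $b$ and independent of $s$.

On $b_*$, let $\xi^-$ be a meromorphic section of $\OOO(-1)$ with a simple pole at infinity and no zeros. Let $\xi^+$ be a smooth section of $\OOO(-2)$ over $\CC$ which near infinity is meromorphic with a simple pole. Since $b_*$ is an embedding, we can choose $\mathsf B$ with $\frac12\mathsf B(\xi^-)\circ db_*\circ j=-\dbar\xi^+$. Then $(s\xi^+,\xi^-)$ is a solution, so $\ell_{b_*}\neq0$. Take $\varepsilon$ so small that $\ell_b\neq0$ for all lines within $\varepsilon$ of $b_*$. For small $s\neq0$ the conclusion holds for $I_s$, and by compactness it holds for all nearby structures.
\end{proof}

\subsection{Limits of solutions}

\begin{lemma}\label{limit}
Suppose that $q_k\to q$, $z_k\to z_0$, $t_k\to0$ and $t_k/|t_k|\to\tau$. Let $\phi_k$ solve {\rm(\ref{reduced})} for $q_k$ and lie within $C^0$ distance $\varepsilon$ of $u_{z_k,t_k}$. After passing to a subsequence, $\phi_k\to\phi_0$ away from $z_0$ and $\phi_k(z_k+t_kw)\to b(w)$. Here $\phi_0$ solves {\rm(\ref{reduced})}, $b$ is a holomorphic sphere in $F_0$, and the necks shrink to the point $b(\infty)=\phi_0(z_0)$. If $\mathbf a$ is the normal component of $\partial_x\phi_0(z_0)$, then
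$$\tau\mathbf a\in\Pi(I,b).$$
\end{lemma}
\begin{proof}
We may assume that $A_{\phi_k}$ converges in $C^0$. Away from the neck $R|t_k|\leq|z-z_k|\leq r$ the maps have small oscillation on disks of fixed size, in the coordinate $z$ or $w$ as appropriate. The Calder\'on--Zygmund inequality gives local $L^4_1$ convergence of a subsequence.

For suitable $R_0$ and $r_0$ the neck is mapped into a fixed coordinate ball. There the graph $\tilde\phi_k=(z,\phi_k)$ is holomorphic for a continuous structure close to the standard one. Use cylindrical coordinates, and let $\mathcal E(T)$ be the energy of the graph on the part of the neck at distance at least $T$ from its ends. Stokes' theorem and Wirtinger's inequality give $\mathcal E(T)\leq-K\mathcal E'(T)$. They also bound $\mathcal E(0)$ in terms of the two ends. So $\mathcal E$ decays exponentially, uniformly in $k$. Applying the Calder\'on--Zygmund inequality on bands $B_j$ of unit length, we obtain
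\begin{equation}\label{neck}
\sum_j\|d\tilde\phi_k\|_{L^4(B_j)}\leq\eta(R,r).
\end{equation}
The sum runs over the neck with parameters $(R,r)$, and $\eta\to0$ as $R\to\infty$ and $r\to0$. Hence the necks shrink to a point. The singularities of $\phi_0$ and $b$ are removable, and $b\subset F_0$ by the choice of $\varepsilon$.

On the coordinate ball choose smooth, convergent, $I_k$-complex trivialisations $\Xi_k$ of $TF$. Put $\zeta_k=\Xi_k(\phi_k)\Delta_k$, a function with values in $\CC^5$. By (\ref{linear}), in cylindrical coordinates $\dbar\zeta_k=\mathsf C_k\zeta_k$ for a complex matrix with $|\mathsf C_k|\leq K|d\tilde\phi_k|$. The Cauchy kernel of the cylinder is a multiple of $\coth(\cdot/2)$. It is bounded away from its pole and is locally in $L^{4/3}$. So by (\ref{neck}) a Neumann series gives a solution of $\dbar P_k=\mathsf C_kP_k$ on the neck with $|P_k-1|\leq K\eta$. Then $g_k=P_k^{-1}\zeta_k$ is holomorphic.

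Fix $(R,r)$ with $K\eta<1/2$, and let $m_k$ be the supremum of $|\xi_k(z_k+t_kw)|$ over $|w|\leq2R$. Estimate the positive powers in the Laurent series of $g_k$ on the outer circle, and the other powers on the inner circle. This gives
$$|\xi_k(z_k+t_kw)|\leq K(m_k+|t_kw|)\qquad\text{for }|t_kw|\leq r/2.$$
If $m_k/|t_k|$ were unbounded, then $\xi_k(z_k+t_kw)/m_k$ would subconverge to a nonzero bounded solution of $D_b\xi=0$ on $\CC$. It would extend over infinity, contradicting $\operatorname{Ker}D_b=0$. Hence $\xi_k(z_k+t_kw)/|t_k|$ subconverges to a solution $\xi=O(|w|)$, and $\mathbf a'=\lim\xi/w$ belongs to $\Pi(I,b)$.

Finally we compute the coefficient of $z-z_k$ in $g_k$ as an integral over each boundary circle, for arbitrary $(R,r)$. Let $\Xi$ be the limiting trivialisation at the node. As $k\to\infty$, the outer circle gives $\Xi\mathbf a$. On the inner circle $|t_k|w=(z-z_k)|t_k|/t_k$, so it gives $\bar\tau\,\Xi\mathbf a'$. In both cases the error tends to zero as $R\to\infty$ and $r\to0$. Therefore $\mathbf a'=\tau\mathbf a$.
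\end{proof}

\subsection{Existence of solutions}
For a map $\phi=(v,n^+,n^-)$ within $\varepsilon$ of $u_{z_0,t}$, we consider the normalisations
\begin{equation}\label{norm}
v(z_0)\in\{v_0=0\},\qquad v(z_0+t)\in\{v_0=v_1\},\qquad n^-(1)>0,
\end{equation}
and the nine complex numbers
$$y(\phi)=\Bigl(\frac{v_2}{v_1}(z_0),\ \frac{v_3}{v_1}(z_0),\ v(1),\ \frac{n^-(2)}{n^-(1)},\ \bigl(n^-(1)n^+(j)\bigr)_{j=1,2,3}\Bigr).$$
Here $v(1)\in\CC^3$ is given in affine coordinates. Both definitions extend to pairs $(\phi_0,b)$, if we replace $v(z_0)$ and $v(z_0+t)$ by $b(0)$ and $b(1)$. Let $y_*=y(\phi_*,b_*)$.

\begin{lemma}\label{exist}
Let $0<\varepsilon'<\varepsilon$. For all $(q,z_0,t,y)$ close enough to $(q_0,0,0,y_*)$, with $t\neq0$, there is a solution $\phi$ of {\rm(\ref{reduced})} and {\rm(\ref{norm})} within $\varepsilon'$ of $u_{z_0,t}$ and with $y(\phi)=y$.
\end{lemma}
\begin{proof}
We first show that every such solution within $\varepsilon$ of $u_{z_0,t}$ is within $\varepsilon'$. Otherwise Lemma \ref{limit} produces a limit $(\phi_0,b)$ for $q_0$, different from $(\phi_*,b_*)$, with $z_0=0$ and $y=y_*$. The map $\phi_0$ is holomorphic and lies in a fibre of $F\to\CP^3$. Its components $n^+$ and $n^-$ have degrees $2$ and $1$, and vanish at $0$. Since $\Pi=\bN^-$, the zero of $n^+$ is double. So $n^+=z^2/Q_2$ and $n^-=z/Q_1$ for polynomials $Q_i$ of degree at most $i$. The value $y_*$ determines $\phi_0$ up to the action of $\CC^*$. The condition $n^-(1)>0$ and the strict monotonicity of $\int\mu(\phi_0)\sigma$ under $\mathbb R_+$ then give $\phi_0=\phi_*$. The line $b$ is determined by $b(0)$, $b(\infty)$ and the condition on $b(1)$. So $b=b_*$, a contradiction.

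Next let $q=q_0$. The holomorphic maps in question are
$$\bigl([\tilde v],\ \tilde v^{\otimes2}/Q_2,\ \tilde v/Q_1\bigr),$$
where $\tilde v$ is a vector of linear polynomials with $\tilde v_0=z-z_0$. They are regular, since they have nonnegative degree on all toric divisors. Conditions (\ref{norm}) and the first five entries of $y$ force
$$\tilde v(z)=(z-z_0)\,(1,v(1))+t\,\frac{1-v_1(1)}{1-z_0-t}\,(1-z)\,(0,1,y_1,y_2).$$
The last four entries determine $(Q_1,Q_2)$ up to $\CC^*$, and the two remaining real conditions fix the element of $\CC^*$ as before. These formulas show that there is exactly one solution, that it is nondegenerate, and that its distance from $u_{z_0,t}$ tends to zero as $(z_0,t,y)\to(0,0,y_*)$.

Now fix $(z_0,t,y)$ and join $q_0$ to $q$ by a short path. We have a family of Fredholm problems of index $24-6-18=0$ on the maps of class $L^4_1$ within $\varepsilon$ of $u_{z_0,t}$. The set of solutions is compact, because closeness to a fixed continuous map excludes bubbling. By the first paragraph it stays in the interior. The degree modulo two is therefore defined and constant along the path, and it equals one.
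\end{proof}

\subsection{Proof of Theorem \ref{B}}
Let $\mathcal S_q$ be the set of triples $(\phi_0,z_0,b)$ near $(\phi_*,0,b_*)$ such that $\phi_0$ solves (\ref{reduced}), $b$ is a holomorphic sphere in $F_0$, $b(\infty)=\phi_0(z_0)$, and (\ref{norm}) holds. For $q_0$ these equations are transverse, because $\phi_*^*TF$ and $b_*^*TF_0$ are generated by their sections and $\CC^*$ takes care of the two real conditions. So the $\mathcal S_q$ are manifolds depending smoothly on $q$. Their dimension is $22$, the same as $d$.

We claim that for suitable $p$ the map
\begin{align*}
\mathcal S_q\times\Sigma^{p-1}\times\CC&\to(\Sigma\times F/S^1)^{p-1}\times\CP^3,\\
(\phi_0,z_0,b,(x_i),w)&\mapsto\bigl((x_i,[\phi_0(x_i)])_i,\ b(w)\bigr)
\end{align*}
is an immersion into the smooth part of the target near a point with $w=0$, $x_i\in\CC^*$ and $(\phi_0,z_0,b)=(\phi_*,0,b_*)$. It is enough to check this for $q_0$. Suppose that a tangent vector has $\dot\phi_0$ tangent to the orbits at every point of $\CC^*$. Then $\dot v=0$, and $\dot n^+/n^+=-\dot n^-/n^-$ is an imaginary holomorphic function. This function is constant, and it vanishes because $n^-(1)>0$. So $\dot\phi_0=0$. As the tangent space is finite dimensional, finitely many points $x_i$ suffice for this conclusion. Since $z_0$ is the simple zero of $n^-$, we get $\dot z_0=0$ and $\dot b(\infty)=0$. The vector $\dot b(0)$ is tangent to $\{v_0=0\}$ and $b_*$ is transverse to this plane. So the last component gives $\dot w=0$ and $\dot b(0)=0$, and hence $\dot b=0$. This proves the claim.

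Choose $\varepsilon'$ so small that all triples within $\varepsilon'$ of $(\phi_*,0,b_*)$, with $z_0$ small, lie in a region where the above map is an embedding. Take $q=(I,\rho,\delta)$ close enough to $q_0$ for Lemma \ref{exist}, with $\delta>0$ and $I$ as in Lemma \ref{totreal}. For each small $\delta$ these $(I,\rho)$ form an open set with $(I_0,0)$ in its closure.

Let $\mathcal Z\subset\mathcal S_q$ be the set of limits, as $t\to0$, of the solutions given by Lemma \ref{exist}. Take any $(z_0,y)$ in a small ball of $\CC^{10}$ and any $\tau\in S^1$, and let $t\to0$ with phase $\tau$. Lemma \ref{limit} gives a point of $\mathcal Z$ with these values of $z_0$ and $y$, and with
$$\tau\mathbf a^+=\ell_{I,b}(\tau\mathbf a^-)=\bar\tau\,\ell_{I,b}(\mathbf a^-).$$
We have $\mathbf a^-\neq0$, since $\phi_0$ is close to $\phi_*$, and $\ell_{I,b}\neq0$. Therefore $\mathbf a^+\neq0$ and
$$\tau^2=\ell_{I,b}(\mathbf a^-)/\mathbf a^+.$$
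Thus the smooth map $\bigl(z_0,y,\arg(\ell_{I,b}(\mathbf a^-)/\mathbf a^+)\bigr)$, defined on an open subset of $\mathcal S_q$, sends $\mathcal Z$ onto a set with nonempty interior in $\CC^{10}\times S^1$. It follows that the product of $\mathcal Z$ with any open subset of $\Sigma^{p-1}\times\CC$ has Hausdorff dimension at least $21+2p$.

Evaluate the solutions at $x_1,\dots,x_{p-1}$ and at $z_0+tw$, and let $t\to0$. The resulting sequences have no convergent subsequence in $\MMM\times\Sigma^p$. So a Lipschitz image of the limit set contains the embedded image of such a product. The limit set therefore has Hausdorff dimension at least $21+2p=d+2p-1$. \qed

\end{document}
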